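\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\lec}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\uE}{u^{\rm E}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}

\title{Failure of Prandtl's rate in the no-slip inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional Navier-Stokes equations in a circular cylinder, with the no-slip condition and a rigid rotation as initial datum. Prandtl's theory predicts convergence to the Euler flow in $L^2$ at the rate $\nu^{1/4}$. We prove that for a generic smooth force, independent of the viscosity and flat at the initial time, no rate $\nu^\gamma$ with $\gamma>1/6$ holds on any time interval $[0,T]$. The proof constructs, for every $a\in(1/3,1/2)$, a boundary layer of thickness and wall stress $\nu^a$, sustained by a force smaller than any prescribed power of~$\nu$.
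\end{abstract}

\maketitle

\section{Introduction}

We study the vanishing viscosity limit for the three-dimensional incompressible Navier-Stokes equations
\begin{equation}\label{NSE}
 \partial_t u^\nu+u^\nu\cdot\nabla u^\nu-\nu\Delta u^\nu+\nabla p^\nu=f,
 \qquad \nabla\cdot u^\nu=0,\qquad (x,t)\in\Omega\times(0,T),
\end{equation}
with the no-slip boundary condition
\begin{equation}\label{noslip}
 u^\nu=0\quad\text{on }\partial\Omega\times(0,T).
\end{equation}
Setting $\nu=0$ and replacing \eqref{noslip} by $u\cdot n=0$ gives the Euler equations, whose solution we denote by~$\uE$. The basic questions are whether $u^\nu\to\uE$ in the energy norm, and how fast.

For the Navier boundary conditions, these questions are well understood. Masmoudi and Rousset~\cite{MR} proved bounds in Sobolev conormal spaces that are uniform in~$\nu$, and Ayd{\i}n and Kukavica~\cite{AK1} lowered the regularity needed for them; see also~\cite{A}. In~\cite{AK2}, which is the starting point of this paper, they showed that the Euler equations are well-posed for Lipschitz data with four square-integrable and two bounded conormal derivatives. In this theory, the boundary affects the normal derivatives and leaves the tangential ones under control.

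For the no-slip condition, Kato~\cite{K} showed that convergence to a smooth Euler flow is equivalent to the vanishing of the energy dissipation. It is not known whether this always happens. The standard quantitative prediction is Prandtl's: $u^\nu-\uE$ is concentrated in a layer of thickness $\nu^{1/2}$, the wall stress is $O(\nu^{1/2})$, the tangential derivatives stay bounded, and
\begin{equation}\label{Prandtl}
 \sup_{[0,T]}\Vert u^\nu-\uE\Vert_{L^2}\lec\nu^{1/4},
 \qquad
 \nu\int_0^T\Vert\nabla u^\nu\Vert_{L^2}^2\,dt\lec\nu^{1/2}.
\end{equation}
Prandtl's expansion has been justified for analytic data~\cite{SC}, for vorticity supported away from the wall~\cite{Ma}, for Gevrey perturbations of stable shear layers~\cite{GMM}, and under symmetry~\cite{GKLMN}. See~\cite{KVW} for the inviscid limit with data analytic near the wall, \cite{Ke} for a discussion of the rate, and \cite{MM} for a survey. For arbitrary solutions, the known upper bounds~\cite{VY} do not tend to zero with~$\nu$.

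In the opposite direction, Grenier~\cite{G} proved that Prandtl layers can be nonlinearly unstable. Grenier and Nguyen~\cite{GN} obtained a deviation of order one in~$L^\infty$, using forces of size $O(\nu^N)$. These instabilities take place inside the Prandtl layer and are followed only for a time that tends to zero with~$\nu$, so they do not change the exponents in~\eqref{Prandtl}. The separation of Euler and Navier-Stokes flows found by He, Huang, and Yang~\cite{HHY} occurs on the torus, at times of order~$|\log\nu|$. We know of no earlier example in which the exponents in \eqref{Prandtl} fail for a fixed smooth domain, datum, and force.

Theorem~\ref{T01} gives such examples. The domain is a circular cylinder, the datum is a rigid rotation, and the force is smooth, independent of~$\nu$, and as small as we wish. Along a sequence of viscosities, all Leray-Hopf solutions satisfy
\[
 \sup_{[0,T]}\Vert u^\nu-\uE\Vert_{L^2}\ge\nu^{1/6+o(1)},
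 \qquad
 \nu\int_0^T\Vert\partial_y u^\nu\Vert_{L^2}^2\,dt\ge\nu^{1/3+o(1)},
\]
where $y$ is the axial variable. Thus both estimates in \eqref{Prandtl} fail by a power of~$\nu$. Moreover, a single conormal derivative dissipates more energy than the whole Prandtl layer. The underlying flows, described in Theorem~\ref{T02}, have a boundary layer much thicker than Prandtl's and a much thinner viscous sublayer, and they keep this structure for a time of order one.

The mechanism is the centrifugal instability of a boundary layer on a concave wall. We first design a mean flow in which a nonnegative flux carries angular momentum from a moving front to the wall. We then produce this flux as the Reynolds stress of many short pulses. Each pulse starts from a negligible seed and grows by drawing energy from the mean shear. The shear then shortens its wavelength until viscosity removes it. The pulses are weakly nonlinear when a sublayer of thickness $\delta$ satisfies $\delta^3\gg\nu^2$, which limits the wall stress $\nu/\delta$ to~$\nu^{1/3}$. This is the analogue of Malkus's one-third law in convection~\cite{Mal}.

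Several ingredients come from elsewhere. The linear theory of short centrifugal waves is classical~\cite{LS,B,LH}, and Hall and Lakin~\cite{HL} described formally how such waves reshape a boundary layer. Realizing a prescribed stress by oscillations is the principle of convex integration~\cite{DS}. The amplification of small oscillations by the flow itself underlies the blowup constructions in~\cite{CM,O1}. We recall the specific device of sheared pulses, seeded by an exponentially small force and extinguished by viscosity, from the construction of a singular forced Navier-Stokes flow in~\cite{O2}. No result of these papers is used below. What is new here is a mean flow that joins a no-slip wall to an undisturbed Euler flow, and its realization uniformly over all scales between the sublayer and the full layer.

We do not disprove the inviscid limit itself, since our lower bounds tend to zero. We also do not remove the force, and we use the curvature of the wall. The datum is tangent to the wall but does not vanish there, as in the classical experiment of a suddenly stopped cylinder.

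Section~\ref{sec.pre} contains the statements and the notation. In Section~\ref{sec.con}, we construct the mean flow and the pulses and combine them. Section~\ref{sec.main} passes to a force independent of the viscosity.

\section{Preliminaries and the Main Result}\label{sec.pre}

Let
\[
 \Omega=\{x_1^2+x_2^2<1\}\times(\mathbb R/2\pi\mathbb Z),
\]
with cylindrical coordinates $(r,\theta,y)$, and let $z=1-r$ be the distance to the wall. The initial datum is always
\begin{equation}\label{datum}
 u_0=re_\theta.
\end{equation}
When $f=0$, we have $\uE=u_0$. In that case $u^\nu$ is a circular flow governed by a heat equation, and $\Vert u^\nu(t)-u_0\Vert_{L^2}$ is comparable to $(\nu t)^{1/4}$ for $\nu t\le1$.

Let $\cF$ be the Fr\'echet space of fields $f\in C^\infty(\overline\Omega\times[0,1])$ that vanish to infinite order at $t=0$. For $f\in\cF$, the Euler equations have a unique smooth solution $\uE$ on some interval $[0,T_f]$; see~\cite{T}. Leray-Hopf solutions of \eqref{NSE}--\eqref{noslip} exist on $[0,1]$, and we take them weakly continuous in~$L^2$.

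\begin{Theorem}[Failure of Prandtl's rate]\label{T01}
There is a residual, and hence dense, set of forces $f\in\cF$ with the following property. For every family $(u^\nu)_{\nu>0}$ of Leray-Hopf solutions of \eqref{NSE}--\eqref{noslip} with the datum \eqref{datum} and the force~$f$, every $T\in(0,T_f]$, and every $\gamma>1/6$,
\[
 \limsup_{\nu\to0}\,\nu^{-\gamma}\sup_{[0,T]}\Vert u^\nu-\uE\Vert_{L^2}=\infty
 \quad\text{and}\quad
 \limsup_{\nu\to0}\,\nu^{1-2\gamma}\int_0^T\Vert\partial_yu^\nu\Vert_{L^2}^2\,dt=\infty.
\]
\end{Theorem}

We deduce this from the next statement, which holds for every small viscosity. We write $A\approx B$ when $A\lec B\lec A$. Constants are independent of~$\nu$, and $\nu$ is always assumed sufficiently small.

\begin{Theorem}[A thick boundary layer]\label{T02}
Let $1/3<a<1/2$, $T>0$, and $N\in\mathbb N$. For all sufficiently small~$\nu$, there is a force $f^\nu\in C_c^\infty(\Omega\times(0,\infty))$ with
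\[
 \Vert f^\nu\Vert_{C^N_{x,t}}\le\nu^N
\]
for which \eqref{NSE}--\eqref{noslip} with the datum \eqref{datum} has a bounded Leray-Hopf solution $u^\nu$ on $[0,T]$, smooth for $t>0$, with the following properties. For $C\nu^{1-2a}\le t\le T$,
\begin{equation}\label{layer}
 |u^\nu-u_0|\gtrsim1\quad\text{for }z\le\tfrac13\nu^at,
 \qquad\text{and}\qquad
 \nu\,\partial_zu^\nu_\theta\approx\nu^a\quad\text{on }\partial\Omega.
\end{equation}
In particular, $\Vert u^\nu(t)-u_0\Vert_{L^2}^2\gtrsim\nu^at$. In addition,
\begin{equation}\label{diss}
 \nu\int_0^T\Vert\partial_yu^\nu\Vert_{L^2}^2\,dt\ge\nu^a|\log\nu|^{-C}.
\end{equation}
\end{Theorem}

We shall use the weak-strong stability estimate of Serrin~\cite{Se}. If $u$ and $u'$ are Leray-Hopf solutions with the same datum and with forces $f$ and~$f'$, and if $u$ is bounded, then
\begin{equation}\label{serrin}
 \sup_{[0,T]}\Vert u'-u\Vert_{L^2}^2+\nu\int_0^T\Vert\nabla(u'-u)\Vert_{L^2}^2\,dt
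 \le C(\nu,T,\Vert u\Vert_{L^\infty})\int_0^T\Vert f'-f\Vert_{L^2}^2\,dt.
\end{equation}
In particular, the solution in Theorem~\ref{T02} is the only Leray-Hopf solution with its datum and force.

Given $a\in(1/3,1/2)$, set
\begin{equation}\label{param}
 \delta=\nu^{1-a},\qquad
 \eps=\nu^{1/2}\delta^{-3/4}=\nu^{(3a-1)/4},\qquad
 \Lambda=|\log\nu|^2.
\end{equation}
Note that $\nu/\delta=\eps^2\delta^{1/2}=\nu^a\le\eps$. Also, $\eps\Lambda^C\to0$ for every~$C$, while $e^{-c\Lambda}$ is smaller than every power of~$\nu$. We use the wall variables
\[
 Z=z/\delta,\qquad s=\nu t/\delta^2,
\]
so that $r=1-\delta Z$ and $\delta s=\nu^at$. Finally, let
\[
 \cE(u)=\partial_tu+u\cdot\nabla u-\nu\Delta u.
\]

The proof of Theorem~\ref{T02} has three parts. Proposition~\ref{P.Mean} provides a circular flow that solves the equations up to the divergence of a flux. Proposition~\ref{P.Pulse} realizes a flux supported in a small box by an oscillation supported in the same box. In Section~\ref{sec.split}, we replace the flux by a sum of pieces lying in disjoint boxes.

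\section{Construction of the boundary layer}\label{sec.con}

\subsection{The mean flow}

For a flux $F=F(Z,s)$, let $b[F]$ be the solution, regular at the axis, of
\begin{equation}\label{mean}
 r^3\partial_sb=\partial_Z(r^3\partial_Zb+F),\qquad b|_{Z=0}=0,\qquad b|_{s=0}=1.
\end{equation}
For $F=0$, this is the heat equation for radial functions in a ball of radius $1/\delta$ in~$\mathbb R^4$. The differential equation in \eqref{mean} gives
\begin{equation}\label{meanNS}
 \cE(rbe_\theta)=-rb^2e_r-r^{-2}\partial_r(\nu^aF)\,e_\theta,
\end{equation}
and the first term on the right is a gradient.

With a large constant $s_0$ to be fixed, let
\[
 W=\{\tfrac14\le Z\le s+1,\ s\ge s_0\},\qquad L=\min(Z,\,s+2-Z).
\]
We call a smooth function $F\ge0$ \emph{tame at scale $L$} if $F\lec1$ and
\[
 |\partial^\beta F|\le C_\beta L^{-|\beta|}F\,(1+|\log F|)^{C_\beta}
\]
for every multi-index~$\beta$, where the right side is zero when $F=0$. The function $e^{-1/p}$, extended by zero to $p\le0$, is tame at scale one. Products of tame functions are tame.

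\begin{Proposition}\label{P.Mean}
There are constants $s_0<s_1$ such that, for every fixed $K$ and all small~$\nu$, there is a flux $F$, defined for $s\le K\nu^{2a-1}$, for which $F$ and $b=b[F]$ have the following properties.
\begin{enumerate}
\item[(i)] $F$ is supported in $\{\frac13\le Z\le s+\frac12,\ s\ge s_0+1\}$ and is tame at scale~$L$. Also, $F\approx1$ when $s/3\le Z\le2s/3$ and $s\ge s_1$.
\item[(ii)] In $W$, we have $b\approx1$, $\partial_Zb\gtrsim(\Lambda L)^{-1}$, and $|\partial^\beta b|\lec L^{-|\beta|}$ for every~$\beta$.
\item[(iii)] For $s\ge s_1$, we have $1-b\gtrsim1$ when $Z\le s/3$, and $\partial_Zb\approx1$ at $Z=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: The wall and front profiles.}
Let $\psi$ be smooth and nondecreasing, with $\psi(p)=0$ for $p\le0$, $\psi(p)=e^{-1/p}$ for small $p>0$, and $\psi(p)=\frac12-1/\log p$ for large~$p$. Define
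\[
 Y(p)=\int_0^\infty e^{-p'}\psi(p+p')\,dp'.
\]
Then $Y-Y'=\psi$, $0<Y<\frac12$, $Y'>0$, and $Y(p)=Y(0)e^p$ for $p\le0$. For large~$p$,
\[
 \tfrac12-Y\approx\frac1{\log p},\qquad Y'\approx\frac1{p\log^2p},\qquad |Y^{(j)}|\lec p^{-j}.
\]
Next, choose a smooth function $B$ on $[0,\infty)$ with $B(p)=p/2$ on $[0,\frac12]$, $0<B'<\frac12$ on $(\frac12,\infty)$, and $B=Y$ for large~$p$. We also require $\frac12-B'(p)=e^{-1/(p-1/2)}$ just to the right of~$\frac12$.

Two changes of variable account for the curvature. Let $\varrho(Z)=\int_0^Zr^{-3}\,dZ'$. Let $e^{-\zeta(Z)}$ be the regular solution of $(r^3g')'=r^3g$ with $g(0)=1$, so that
\begin{equation}\label{zeta}
 r^3(\zeta')^2-(r^3\zeta')'=r^3.
\end{equation}
This solution is a multiple of $I_1(R)/R$, where $R=r/\delta$ and $I_1$ is the modified Bessel function. The expansion $I_1(R)=(2\pi R)^{-1/2}e^R(1+O(R^{-1}))$, which may be differentiated, gives
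\[
 \zeta'=1+O(\delta),\qquad \zeta^{(j)}=O(\delta^j)\quad(j\ge2)
\]
for $r\ge\frac12$, and $e^{-\zeta}\lec e^{-Z/2}$ everywhere. In $W$, we have $\delta Z\lec\delta s\lec\nu^a$, and thus $\zeta=Z+o(1)$.

\emph{Step 2: A model solution.}
Let $\chi$ be smooth and nonincreasing, equal to one on $(-\infty,\frac13]$, with $\chi(p)+\chi(1-p)=1$. For $s\ge s_0$, put $\xi=s-\zeta(Z)$ and
\[
 b^*=\chi(Z/s)B(\varrho)+\bigl(1-\chi(Z/s)\bigr)\bigl(1-Y(\xi)\bigr)+q(s)\chi'(Z/s),
\]
where $q(s)$ is determined by
\begin{equation}\label{mass}
 \int_0^{1/\delta}r^3(1-b^*)\,dZ=\frac s2.
\end{equation}
For $q=0$, the left side of \eqref{mass} equals
\[
 \int_0^\infty r^6\chi(Z/s)(1-B(\varrho))\,d\varrho
 +\int_0^s\frac{r^3}{\zeta'}\bigl(1-\chi(Z/s)\bigr)Y(\xi)\,d\xi
 +Y(0)\,r^3\zeta'\big|_{\xi=0},
\]
where the last term is the integral over $\{\xi<0\}$. In the flat case $r=1$, $\varrho=\zeta=Z$, and for $s_0$ large, the symmetry of $\chi$ shows that this is $s/2+\int_0^\infty(Y-B)+Y(0)$. The curvature changes the weights multiplying $1-B$ and $Y$ by $O(\delta s)$, and their $j$-th derivatives in $s$ by $O(\delta s^{1-j})$. Since $\int r^3\chi'(Z/s)\,dZ=-s(1+O(\delta s))$, we get
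\[
 |q^{(j)}|\lec(s^{-1}+\delta s)s^{-j}.
\]
If $s_0$ is large and $\nu$ is small, then $s^{-1}+\delta s$ is an arbitrarily small multiple of $\log^{-2}s$. The term of $\partial_Zb^*$ in which the derivative falls on $\chi$ is $-s^{-1}\chi'(1-Y-B)$, which is nonnegative. Therefore, in~$W$,
\begin{equation}\label{bstar}
 b^*\approx1,\qquad \partial_Zb^*\gtrsim\frac1{L\log^2s},\qquad |\partial^\beta b^*|\lec L^{-|\beta|}.
\end{equation}

\emph{Step 3: The flux.}
The function $b^*$ vanishes at $Z=0$ and solves the differential equation in \eqref{mean} with the flux
\[
 F^*=\frac12-r^3\partial_Zb^*+\int_0^Zr^3\partial_sb^*\,dZ'.
\]
For $Z\le s/3$, this is $F^*=\frac12-B'(\varrho)$. For $s/3\le Z\le2s/3$, we have $|\nabla_{Z,s}b^*|\lec(s\log s)^{-1}$, and so $F^*=\frac12+O(1/\log s)$. For $Z\ge2s/3$, the identity \eqref{zeta} gives $\partial_ZF^*=-r^3(\zeta')^2\psi'(\xi)$, while \eqref{mass} shows that $F^*$ vanishes at the axis. Hence, in this region, $F^*=0$ for $\xi\le0$, and
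\[
 F^*=\int_0^\xi(r^3\zeta')\big|_{\zeta=s-\xi'}\,\psi'(\xi')\,d\xi'\approx\psi(\xi)
 \qquad\text{for }\xi>0.
\]
Differentiating these three formulas shows that $F^*$ is tame at scale~$L$, once $s_0$ is fixed large enough. It is supported in $\{\frac13\le Z\le s+\frac12\}$.

\emph{Step 4: The initial datum.}
Let $\chi_0(s)$ be a tame cutoff, equal to zero for $s\le s_0+1$ and to one for $s\ge s_0+2$. Set $b^0=b[0]$ and $b^1=b[\chi_0F^*]$. For $s\ge s_0+2$, the difference $b^1-b^*$ solves the heat equation with the Dirichlet condition, and it is $O(e^{-Z/2})$ at $s=s_0+2$. The Dirichlet heat kernel is dominated by the free one. At time~$s$, the integral of the free kernel over the sphere at depth $Z'$ is $O(s^{-1/2}e^{-(Z-Z')^2/8s})$. It follows that
\[
 |b^1-b^*|\lec s^{-1/2}e^{-cZ^2/s}\qquad\text{for }Z\le2s,\quad s\ge2s_0+4.
\]
We also have the standard bound $0\le1-b^0\lec e^{-cZ^2/s}$. Interior estimates on parabolic cylinders of radius $\frac1{10}\min(Z,\sqrt s)$ now give
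\begin{equation}\label{heat}
 |\partial^\beta b^0|\lec Z^{-|\beta|},\qquad
 |\partial^\beta(b^1-b^*)|\lec s^{-1/2}Z^{-|\beta|}
\end{equation}
in $W\cap\{s\ge4s_0\}$. Boundary estimates give $|\partial_Zb^0|\lec1$ and $|\partial_Z(b^1-b^*)|\lec s^{-1/2}$ at $Z=0$. Since $L\le Z$, we can fix $s_1$ so large that $b^1$ satisfies \eqref{bstar} in $W\cap\{s\ge s_1\}$. We may also assume that, for $s\ge s_1$, we have $b^1\le\frac34$ when $Z\le s/3$, and $\partial_Zb^1\approx1$ at the wall.

By the maximum principle, $0\le b^0\le1$ and $\partial_Zb^0\ge0$. As $\delta\to0$, the function $b^0$ converges to $\operatorname{erf}(Z/2\sqrt s)$ with all derivatives on the compact set $W\cap\{s\le s_1\}$. Thus $b^0$ and $\partial_Zb^0$ are bounded below there, while all derivatives of $b^0$ and $b^1$ are bounded. For a sufficiently small constant $\eta>0$, the pair
\[
 F=\eta\chi_0F^*,\qquad b=b[F]=(1-\eta)b^0+\eta b^1
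\]
therefore satisfies (i)--(iii). Here we used $\log^2s\lec\Lambda$.
\end{proof}

\subsection{The pulses}

Consider a box
\[
 \mathcal B=\{|x|\le1,\ \tau\in I\}\subset\Omega\times(0,\infty),\qquad
 x=\frac{r-r_0}\ell,\qquad \tau=\frac{t-t_0}{\sqrt\ell},
\]
where $I$ is a closed interval containing zero and
\begin{equation}\label{box}
 \delta\lec\ell\lec\nu^a,\qquad 1-r_0\lec\nu^a,\qquad |I|\approx\Lambda^4.
\end{equation}
The box includes all values of $\theta$ and~$y$. In this subsection, $x$ is the scalar variable just defined.

A function of $(x,\tau)$, depending on $\nu$ and on the box, belongs to the class $\cS$ if each of its derivatives is bounded by $C\Lambda^C$. The constant may depend on the order of the derivative, but not on $\nu$ or the box. The class $\cS$ is an algebra, closed under differentiation and under integration in~$\tau$. It contains all real powers of those elements that are bounded below by~$\Lambda^{-C}$. If $\log g\in\cS$, then $g\cS$ is closed under differentiation, and if also $g\lec1$, then $g\in\cS$.

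\begin{Proposition}\label{P.Pulse}
Let $\bar u=r\bar b(r,t)e_\theta$ and $H=h(x,\tau)\beta(\tau)$ satisfy the following conditions in~$\mathcal B$.
\begin{enumerate}
\item[(a)] $\bar b-b_*\in\eps\cS$, where $b_*=b_*(x)\in\cS$, $b_*\approx1$, and $\sigma=-b_*'$ satisfies $\Lambda^{-1}\lec\sigma\lec1$.
\item[(b)] $\beta\in\cS$ is nonnegative, is supported in the interior of~$I$, and has integral at least one.
\item[(c)] $0\le h\lec1$, $h=0$ for $|x|\ge\frac12$, $\log(h+e^{-\Lambda})\in\cS$, and $|\partial_\tau\log(h+e^{-\Lambda})|\lec\eps$.
\end{enumerate}
Then, for every $N$ and all small~$\nu$, there are smooth fields $\tilde u$, $\nabla\tilde p$, and $\tilde f$, supported in~$\mathcal B$, such that $\nabla\cdot\tilde u=0$ and
\begin{equation}\label{pulse}
 \cE(\bar u+\tilde u)-\cE(\bar u)+\nabla\tilde p
 =r^{-2}\partial_r\bigl(\eps^2\sqrt\ell\,H\bigr)e_\theta+\tilde f,
 \qquad \Vert\tilde f\Vert_{C^N}\le\nu^N.
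\end{equation}
Moreover, $|\tilde u|\le\eps\Lambda^C$ and
\begin{equation}\label{pulselow}
 \nu\int\Vert\partial_y\tilde u\Vert_{L^2}^2\,dt\ge\Lambda^{-C}\eps^2\ell\int_{-1}^1h(x,0)\,dx.
\end{equation}
\end{Proposition}

\begin{proof}
We use two successive pulses of opposite handedness, so that their fluxes of axial momentum cancel. Let $I_\pm\subset I$ be disjoint intervals of length $|I|/4$, with centers~$\tau_\pm$. Let $\chi_\pm(\tau)\in\cS$ be translates of one cutoff, supported in the interior of $I_\pm$ and equal to one on its middle half. Choose positive integers $\lambda$ and $n$ so that
\[
 \vartheta:=\nu\lambda^2\sqrt\ell\approx\Lambda^{-1},\qquad
 \kappa:=\frac n{\lambda\sqrt\ell}\approx\Lambda^{-5}.
\]
This is possible because the required sizes of $\lambda$ and $n$ are, up to powers of~$\Lambda$, $\nu^{-1/2}\ell^{-1/4}$ and $\nu^{-1/2}\ell^{1/4}$, and both tend to infinity. Put $\rho=(\lambda\ell)^{-1}$. By \eqref{param} and \eqref{box},
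\begin{equation}\label{small}
 \rho,\quad \ell,\quad r-1,\quad \nu\sqrt\ell,\quad \nu n\quad\in\ \eps\cS.
\end{equation}

\emph{Step 1: The equations for the profiles.}
We look for the total velocity in the form
\begin{equation}\label{ansatz}
 \bar u+\tilde u=rb\,e_\theta+\eps^2\sqrt\ell\,Ve_y
 +\eps\bigl(\sqrt\ell\,v_1e_r+v_2e_\theta+\sqrt\ell\,v_3e_y\bigr),
\end{equation}
where
\[
 b=\bar b+\eps^2r^{-3}\partial_xm_1,\qquad V=r^{-1}\partial_xm_2,\qquad m_i=m_i(x,\tau).
\]
For $\tau\in I_\pm$, the functions $v_i=v_i^\pm(x,\tau,\phi)$ are trigonometric polynomials in $\phi$ with zero mean, evaluated at
\[
 \phi=n\theta\pm\lambda y+\varphi(r,t).
\]
The phase is transported by the full mean flow, that is,
\[
 \partial_t\varphi+nb\pm\lambda\eps^2\sqrt\ell\,V=0.
\]
We prescribe $\varphi$ at $\tau=\tau_\pm$ so that $\mu=\lambda^{-1}\partial_r\varphi$ equals a function $\mu_0(x)$, chosen in Step~2. Then
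\begin{equation}\label{mu}
 \mu=\mu_0-\int_{\tau_\pm}^\tau\bigl(\kappa\,\partial_xb\pm\eps^2\partial_xV\bigr)\,d\tau'.
\end{equation}
On profiles, $\lambda^{-1}\partial_r$ acts as $\partial_*=\mu\partial_\phi+\rho\partial_x$. The field \eqref{ansatz} is divergence-free when we define
\begin{equation}\label{v3}
 \pm v_3=-\mu v_1-\kappa r^{-1}v_2-\rho r^{-1}\partial_x(r\partial_\phi^{-1}v_1),
\end{equation}
where $\partial_\phi^{-1}$ is the primitive with zero mean. The unknowns are thus
\[
 X=(v_1^+,v_2^+,v_1^-,v_2^-,m_1,m_2).
\]

By the equation for $\varphi$ and \eqref{v3}, the scalar operator $\sqrt\ell\,(\partial_t+(\bar u+\tilde u)\cdot\nabla-\nu\Delta)$ acts on profiles as
\[
 \mathsf D=\partial_\tau
 +\eps\Bigl(v_1\partial_x-r^{-1}\partial_x(r\partial_\phi^{-1}v_1)\,\partial_\phi\Bigr)
 -\vartheta\Bigl(r^{-1}\partial_*r\partial_*+(1+\kappa^2\ell r^{-2})\partial_\phi^2\Bigr).
\]
Note that the large factor $\lambda\ell$ has cancelled from the nonlinear term. The part of $\cE(\bar u+\tilde u)$ with zero mean in $\phi$ equals $\eps(N_1e_r+\ell^{-1/2}N_2e_\theta+N_3e_y)$, where, with the $\phi$-means of the right sides removed,
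\begin{align*}
 N_1&=\mathsf Dv_1-2bv_2-\eps r^{-1}v_2^2+r^{-2}\bigl(\nu\sqrt\ell\,v_1+2\nu n\,\partial_\phi v_2\bigr),\\
 N_2&=\mathsf Dv_2+(r\partial_xb+2\ell b)v_1+\eps\ell r^{-1}v_1v_2+r^{-2}\bigl(\nu\sqrt\ell\,v_2-2\nu n\ell\,\partial_\phi v_1\bigr),\\
 N_3&=\mathsf Dv_3+\eps^2(\partial_xV)v_1.
\end{align*}
The pressure $\mp\eps\lambda^{-1}\partial_\phi^{-1}N_3$ cancels the axial component. What remains is $\eps(G_1e_r+\ell^{-1/2}G_2e_\theta)$, with
\[
 G_1=N_1\mp\partial_*\partial_\phi^{-1}N_3,\qquad G_2=N_2\mp\kappa\ell r^{-1}N_3.
\]

We turn to the mean part of $\cE(\bar u+\tilde u)-\cE(\bar u)$. Its radial component depends only on $(r,t)$ and is absorbed by the pressure. Its other components are
\[
 r^{-2}\partial_r\bigl(\eps^2\sqrt\ell\,M_1\bigr)e_\theta+r^{-1}\partial_r\bigl(\eps^2\ell M_2\bigr)e_y,
\]
where
\begin{align*}
 M_1&=\partial_\tau m_1+r^2\langle v_1v_2\rangle-\vartheta\rho^2r^3\partial_x(r^{-3}\partial_xm_1),\\
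 M_2&=\partial_\tau m_2+r\langle v_1v_3\rangle-\vartheta\rho^2r\,\partial_x(r^{-1}\partial_xm_2).
\end{align*}
The brackets denote the mean in~$\phi$. Since the pulses will be multiplied by $\chi_\pm$ in Step~5, from now on we let $\langle g\rangle$ stand for $\sum_\pm\chi_\pm^2(2\pi)^{-1}\int g^\pm\,d\phi$. With $\tilde H=(h+e^{-\Lambda})\beta$, we want to make
\[
 G_1^\pm,\qquad G_2^\pm,\qquad M_1-\tilde H,\qquad M_2
\]
small to any given order in~$\eps$.

\emph{Step 2: The linear waves.}
Define $\mu_0(x)>0$ by
\[
 (1+\mu_0^2)^{3/2}=\vartheta^{-1}\sqrt{2b_*\sigma}.
\]
The right side is $\gtrsim\Lambda^{1/2}$, and so $\mu_0\ge2$ and $\mu_0\in\cS$. On $I_\pm$, let
\[
 \mu_*=\mu_0+\kappa\sigma(\tau-\tau_\pm),\qquad
 \omega=\Bigl(\frac{2b_*\sigma}{1+\mu_*^2}\Bigr)^{1/2},\qquad
 d=\vartheta(1+\mu_*^2),\qquad
 E=\exp\int_{\tau_\pm}^\tau(\omega-d)\,d\tau'.
\]
Here $\omega$ is the centrifugal growth rate and $d$ is the viscous damping rate. We have $|\mu_*-\mu_0|\lec\Lambda^{-1}$. As a function of~$\mu_*$, the difference $\omega-d$ vanishes at $\mu_0$ and has derivative at most~$-2\vartheta$. Since $\vartheta\kappa\sigma\gtrsim\Lambda^{-7}$,
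\begin{equation}\label{envelope}
 E\le\exp\bigl(-c\Lambda^{-7}(\tau-\tau_\pm)^2\bigr).
\end{equation}
In particular, $E\le e^{-c\Lambda}$ wherever $\chi_\pm\ne1$. Also, $\log E\in\cS$, and $E\approx1$ for $|\tau-\tau_\pm|\le1$.

Let $\alpha(x)=(h(x,0)+e^{-\Lambda})^{1/2}$. Define $\cV_\pm$ as the class of real trigonometric polynomials in $\phi$ with zero mean, with degree bounded independently of $\nu$ and the box, and with coefficients in $\alpha E\cS$ on $[-1,1]\times I_\pm$. Define $\cM$ as the class of functions in $\alpha^2\cS$ that extend smoothly by zero to $\tau\notin I$. By~(c), the ratio $(h+e^{-\Lambda})/\alpha^2$ is $1+o(1)$ and lies in~$\cS$. Hence $\tilde H\in\cM$ and $\int\tilde H\,d\tau\ge\alpha^2/2$.

With $\mathsf D_0=\partial_\tau-d\,\partial_\phi^2$, consider the system
\begin{equation}\label{linear}
 \mathsf D_0\bigl((1+\mu_*^2)v_1\bigr)-2b_*v_2=g_1,\qquad
 \mathsf D_0v_2-\sigma v_1=g_2.
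\end{equation}
For the $j$-th Fourier coefficient in~$\phi$, put $k_1=(1+\mu_*^2)v_1/E$ and $k_2=2b_*v_2/(\omega E)$. Then \eqref{linear} becomes
\begin{equation}\label{ode}
\begin{split}
 \partial_\tau k_1&=\omega(k_2-k_1)-(j^2-1)d\,k_1+g_1/E,\\
 \partial_\tau k_2&=\omega(k_1-k_2)-(j^2-1)d\,k_2-\omega^{-1}(\partial_\tau\omega)k_2+2b_*g_2/(\omega E).
\end{split}
\end{equation}
The off-diagonal coefficients are positive, and $\int|\omega^{-1}\partial_\tau\omega|\,d\tau\lec\Lambda^{-1}$. For every $j\ne0$, the forward propagator of \eqref{ode} therefore has norm at most two in the maximum norm. All coefficients belong to~$\cS$, so differentiating \eqref{ode} costs only powers of~$\Lambda$. We draw two conclusions.

First, if $g_1,g_2\in\cV_\pm$, then the solution of \eqref{linear} that vanishes at the left endpoint of $I_\pm$ belongs to $\cV_\pm^2$.

Second, take $j=1$, $g_1=g_2=0$, and $k_1=k_2=1$ at the left endpoint. By the maximum and minimum principles, $k_1$ and $k_2$ remain in $[\frac12,2]$. This gives a homogeneous solution $(U_1,U_2)\cos\phi$ of \eqref{linear} with
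\begin{equation}\label{U}
 U_1,U_2\in E\cS,\qquad U_1,U_2\ge\Lambda^{-C}E.
\end{equation}
The solutions on $I_+$ and $I_-$ are translates of each other in~$\tau$.

\emph{Step 3: The leading order.}
Let $\cX=\cV_+^2\times\cV_-^2\times\cM^2$ and
\[
 \cN(X)=\bigl(G_1^+-\kappa\mu_*G_2^+,\ G_2^+,\ G_1^--\kappa\mu_*G_2^-,\ G_2^-,\ M_1-\tilde H,\ M_2\bigr).
\]
For $X\in\cX$, hypothesis (a) and \eqref{mu} give $b-b_*\in\eps\cS$ and $\mu-\mu_*\in\eps\cS$. By \eqref{small}, we then have, modulo $\eps\cV_\pm$,
\[
 G_1\equiv\mathsf D_0v_1-2b_*v_2+\mu_*\mathsf D_0(\mu_*v_1+\kappa v_2),\qquad
 G_2\equiv\mathsf D_0v_2-\sigma v_1.
\]
Since $\partial_\tau\mu_*=\kappa\sigma$, the pair $(G_1-\kappa\mu_*G_2,G_2)$ agrees modulo $\eps\cV_\pm$ with the left sides of~\eqref{linear}. Thus we may write $\cN=\cN_0+\eps\cN_1$. The first four components of $\cN_0$ are the left sides of \eqref{linear}, and the last two are
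\begin{equation}\label{N0}
 \partial_\tau m_1+\langle v_1v_2\rangle-\tilde H,\qquad
 \partial_\tau m_2+\bigl\langle\mp v_1(\mu_*v_1+\kappa v_2)\bigr\rangle.
\end{equation}
The map $\cN_1$ is a finite sum of multilinear expressions in~$X$, with coefficients in~$\cS$, built from derivatives, $\partial_\phi^{-1}$, means in~$\phi$, and the integral in~\eqref{mu}. Each term in its first four components contains a factor from~$\cV_\pm$. Each term in the last two contains a factor from $\cM$, or two factors from $\cV_\pm$ under the brackets. Since $\alpha E\in\cS$, all these multilinear maps take values in~$\cX$.

Define
\[
 P_1(x)=\frac12\int\chi_+^2U_1U_2\,d\tau,\qquad
 P_2(x)=\frac12\int\chi_+^2U_1(\mu_*U_1+\kappa U_2)\,d\tau.
\]
By \eqref{U}, both functions belong to $\cS$ and are at least~$\Lambda^{-C}$. Let
\[
 A(x)=\Bigl(\frac1{2P_1}\int\tilde H\,d\tau\Bigr)^{1/2},\qquad
 (v_1^\pm,v_2^\pm)=A\,(U_1,U_2)\cos\phi.
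\]
Then $A/\alpha$ and $\alpha/A$ belong to~$\cS$. With these waves, the terms in \eqref{N0} other than $\partial_\tau m_i$ have zero integral in~$\tau$. For the first expression this is the definition of~$A$, and for the second the two pulses cancel. Integrating in $\tau$ yields $m_1,m_2\in\cM$, and so an element $X_0\in\cX$ with $\cN_0(X_0)=0$.

\emph{Step 4: Corrections of all orders.}
We claim that $D\cN_0(X_0)$ has a linear right inverse $\mathcal R\colon\cX\to\cX$. Given an element of~$\cX$, first solve the two systems \eqref{linear} as in Step~2. Then add the homogeneous solutions
\[
 c_\pm(x)A\,(U_1,U_2)\cos\phi.
\]
This changes the $\tau$-integrals of the linearizations of \eqref{N0} by
\[
 2A^2P_1(c_++c_-)\qquad\text{and}\qquad-2A^2P_2(c_+-c_-).
\]
The integrals to be matched lie in $\alpha^2\cS$, so they are matched by a unique choice of $c_\pm\in\cS$. The remaining terms have zero integral and lie in~$\cM$. Their primitives in $\tau$ give the last two components, and the claim follows.

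For $X\in X_0+\eps\cX$ and $X'\in\eps^k\cX$ with $k\ge1$, multilinearity gives
\[
 \cN(X+X')-\cN(X)-D\cN_0(X_0)X'\in\eps^{k+1}\cX.
\]
Since $\cN(X_0)\in\eps\cX$, the iterates $X_{k+1}=X_k-\mathcal R\cN(X_k)$ satisfy, by induction,
\begin{equation}\label{iterate}
 X_k\in X_0+\eps\cX,\qquad \cN(X_k)\in\eps^{k+1}\cX.
\end{equation}
We take only finitely many steps, and the classes control all derivatives, so the loss of derivatives in $\cN_1$ is harmless.

\emph{Step 5: Localization.}
Multiply all components of $X_k$ by a cutoff in $x$ that is supported in $(-1,1)$ and equals one on $[-\frac12,\frac12]$. Multiply the waves also by~$\chi_\pm$. Define $\varphi$, $v_3$, and the pressure from the new profiles as in Step~1, and define $\tilde u$ by~\eqref{ansatz}. This field is smooth, divergence-free, supported in~$\mathcal B$, and bounded by~$\eps\Lambda^C$.

We have $\alpha=e^{-\Lambda/2}$ for $|x|\ge\frac12$. Together with \eqref{envelope}, this shows that the cutoffs change $G_1$, $G_2$, $M_1$, and $M_2$ by elements of $e^{-c\Lambda}\cS$. The same bound holds for $\tilde H-H$. Hence, by \eqref{iterate}, the identity in \eqref{pulse} holds with a force whose profiles lie in $\eps^{k+1}\cS$, up to the explicit scaling factors in Step~1. These factors, and up to $N$ derivatives in the original variables, cost at most $\nu^{-C_N}$, where $C_N$ does not depend on~$k$. Choosing $k$ large gives the bound in~\eqref{pulse}.

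Finally, for $|x|\le\frac12$ and $|\tau-\tau_+|\le1$, the coefficient of $\cos\phi$ in $v_2$ is at least $\Lambda^{-C}\alpha$, by \eqref{U} and~\eqref{iterate}. Therefore
\[
 \nu\int\Vert\partial_y\tilde u\Vert_{L^2}^2\,dt
 \ge\Lambda^{-C}\nu\lambda^2\eps^2\ell^{3/2}\int_{-1/2}^{1/2}\alpha^2\,dx,
\]
which implies \eqref{pulselow}, since $\nu\lambda^2\sqrt\ell\approx\Lambda^{-1}$.
\end{proof}

\subsection{Splitting the flux}\label{sec.split}

Let $s_T=T\nu^{2a-1}$, and take $F$ and $b$ from Proposition~\ref{P.Mean}, with $K$ a large multiple of~$T$. On the support of~$F$, the distance to $\partial W$ is comparable to~$L$.

By Whitney's covering lemma, there are open squares $Q$ in the $(Z,s)$-plane with the following properties. The side $L_Q$ is comparable to the distance from $Q$ to~$\partial W$. The concentric squares $\frac12Q$ cover the interior of~$W$. The closed squares $2Q$ lie in~$W$, and each of them meets a bounded number of the others, all of comparable size. To each $Q$ attach the tensor product of two rescaled copies of $\exp(-1/(1-p^2))$, and divide by the sum of these functions. This gives a partition of unity $\{\chi_Q\}$, with $\chi_Q$ tame at scale~$L_Q$. We keep only the squares that meet $\operatorname{supp}F\cap\{s\le s_T\}$. For these, $1\lec L_Q\lec s_T$, and $L\approx L_Q$ on~$2Q$.

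Next, we assign different times to neighboring squares. Color the squares with a bounded number of colors, so that two distinct squares whose doubles meet have different colors. Choose integers $i_Q$ with $2^{i_Q}\approx L_Q^{1/2}$. Then $|i_Q-i_{Q'}|\le K_0$ for neighbors, with a fixed~$K_0$. To each color $c$ attach a closed interval $J_c\subset(0,1)$ such that
\[
 (J_c+\mathbb Z)\cap2^i(J_{c'}+\mathbb Z)=\emptyset\qquad\text{for }c\ne c'\text{ and }|i|\le K_0.
\]
It suffices to take short intervals whose centers, together with~$1$, are linearly independent over~$\mathbb Q$. Set
\[
 P_Q=2^{i_Q}\Lambda^4\sqrt\delta.
\]
We call the time intervals $P_Q(J_c+j)$, where $j\in\mathbb Z$ and $c$ is the color of~$Q$, the \emph{slots} of~$Q$. Neighboring squares have disjoint slots. In the variable~$s$, the period $P_Q$ is comparable to $\Lambda^4\eps^2L_Q^{1/2}$, which is much smaller than~$L_Q$.

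For each color, fix a smooth nonnegative $1$-periodic function $\beta_c$ with mean one, supported in the interior of $J_c+\mathbb Z$. Put $\beta_Q=\beta_c(t/P_Q)$ and
\[
 \bar F=\sum_QF\chi_Q\beta_Q.
\]
We now adjust $b$ to this flux. Let $\beta_Q^{(-l)}$ be the $l$-fold periodic primitive of $\beta_Q-1$ in the variable~$s$, with zero mean, so that
\[
 |\beta_Q^{(-l)}|\lec\bigl(\Lambda^4\eps^2L_Q^{1/2}\bigr)^l.
\]
With $\mathcal A=r^3\partial_Zr^{-3}\partial_Z-\partial_s$ and a large integer~$k$, define
\[
 \tilde m=\sum_Q\sum_{l=1}^k\beta_Q^{(-l)}\mathcal A^{l-1}(F\chi_Q),\qquad
 R=\sum_Q\beta_Q^{(-k)}\mathcal A^k(F\chi_Q),\qquad
 \bar b=b+r^{-3}\partial_Z\tilde m.
\]
The sum telescopes to give $-\mathcal A\tilde m=\bar F-F-R$ for $s\le s_T$. Therefore,
\begin{equation}\label{bbar}
 \bar b=b[\bar F-R]\qquad\text{for }s\le s_T.
\end{equation}
On $F\chi_Q$, each application of $\mathcal A$ gains a factor~$L_Q^{-1}$. Consequently,
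\begin{equation}\label{bbar2}
 |\bar b-b|\lec\Lambda^4\eps^2,\qquad |R|\lec(\Lambda^4\eps^2)^k,
\end{equation}
and $\Vert R\Vert_{C^{N+1}_{x,t}}\le\nu^{N+1}$ if $k$ is large.

\subsection{Conclusion of the construction}

\begin{proof}[Proof of Theorem~\ref{T02}]
For each square $Q$, and each of its slots that meets the time range of~$Q$, consider the following box. We take $\ell=\delta L_Q$, we let $r_0$ be the radius at the center of~$Q$, and we let $I$ be the slot, with $t_0$ at its center. This box lies in $2Q$ and satisfies~\eqref{box}. All these boxes are pairwise disjoint.

We check the hypotheses of Proposition~\ref{P.Pulse} with
\[
 \bar u=r\bar be_\theta,\qquad b_*=b|_{t=t_0},\qquad h=L_Q^{-1/2}F\chi_Q,
\]
and with $\beta$ the restriction of $\beta_Q$ to the slot. Observe that
\[
 \partial_x=-L_Q\partial_Z,\qquad \partial_\tau=\eps^2L_Q^{1/2}\partial_s.
\]
Thus Proposition~\ref{P.Mean}(ii) gives the conditions on~$b_*$, as well as $b-b_*\in\eps^2\cS$. The formula for $\tilde m$ gives $\bar b-b\in\eps^2\cS$, and (a) follows. Condition (b) is clear. Since $F\chi_Q$ is tame, and $p|\log p|^C$ is increasing near zero, every $(x,\tau)$-derivative of $h$ is bounded by $C\Lambda^C(h+e^{-\Lambda})$. A derivative in $\tau$ gains an additional factor~$\eps^2$. This proves~(c).

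Apply Proposition~\ref{P.Pulse} in every box, and set
\[
 u^\nu=\bar u+\sum\tilde u.
\]
Since the boxes are disjoint,
\[
 \cE(u^\nu)=\cE(\bar u)+\sum\bigl(\cE(\bar u+\tilde u)-\cE(\bar u)\bigr).
\]
We have $\eps^2\sqrt\ell\,H=\nu^aF\chi_Q\beta_Q$ in each box, so these fluxes add up to~$\nu^a\bar F$. By \eqref{meanNS}, \eqref{pulse}, and \eqref{bbar}, the field $u^\nu$ solves \eqref{NSE} on $(0,T]$ with
\[
 f^\nu=\nu^ar^{-2}\partial_rR\,e_\theta+\sum\tilde f.
\]
This force is compactly supported in $\Omega\times(0,\infty)$. Using Proposition~\ref{P.Pulse} with $N+1$ in place of~$N$, we obtain $\Vert f^\nu\Vert_{C^N}\le\nu^N$.

Outside~$W$, and in particular near the wall and for small times, $u^\nu=rbe_\theta$. Hence $u^\nu$ satisfies \eqref{noslip} and \eqref{datum}, and for small times it is the unforced circular flow. It is bounded, is smooth for $t>0$, and satisfies the energy equality. Everywhere,
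\[
 |u^\nu-rbe_\theta|\lec\eps\Lambda^C,
\]
by \eqref{bbar2} and Proposition~\ref{P.Pulse}. Thus \eqref{layer} follows from Proposition~\ref{P.Mean}(iii).

To prove \eqref{diss}, choose $Q$ so that $\frac12Q$ contains the point $(Z,s)=(s_T/4,s_T/2)$. Then $L_Q\approx s_T$, and $F\chi_Q\gtrsim1$ on a square of side comparable to $s_T$ around this point, contained in $\{s\le s_T\}$. The number of slots of $Q$ that cross this square is $\gtrsim1/P_Q\approx\Lambda^{-4}\ell^{-1/2}$. By \eqref{pulselow}, each of them contributes at least $\Lambda^{-C}\eps^2\ell L_Q^{-1/2}$ to the left side of~\eqref{diss}. The total is at least
\[
 \Lambda^{-C}\eps^2(\ell/L_Q)^{1/2}=\Lambda^{-C}\eps^2\delta^{1/2}=\Lambda^{-C}\nu^a.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{T01}}\label{sec.main}

For $j\in\mathbb N$, consider the forces $f\in\cF$ for which there exist $\nu,T\in(0,1/j)$ such that
\begin{equation}\label{O1}
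 \int_0^T\Vert f\Vert_{L^2}\,dt<\nu
\end{equation}
and such that every Leray-Hopf solution with viscosity~$\nu$, datum~$u_0$, and force $f$ satisfies
\begin{equation}\label{O2}
 \Vert u^\nu(T)-u_0\Vert_{L^2}^2>\nu^{1/3+1/j},\qquad
 \nu\int_0^T\Vert\partial_yu^\nu\Vert_{L^2}^2\,dt>\nu^{1/3+1/j}.
\end{equation}
Let $\mathcal O_j$ be the interior of this set.

We claim that $\mathcal O_j$ is dense. Since the elements of $\cF$ are flat at $t=0$, the forces that vanish near $t=0$ are dense in~$\cF$. Let $f_1$ be such a force, and choose $T<1/j$ so that $f_1=0$ on $[0,T]$. Fix $N\ge2$ and
\[
 \tfrac13<a<\min\bigl(\tfrac12,\tfrac13+\tfrac1j\bigr),
\]
and let $f^\nu$ be given by Theorem~\ref{T02}. On $[0,T]$, the force $f_1+f^\nu$ coincides with~$f^\nu$. For small~$\nu$, it therefore satisfies \eqref{O1}, and the solution from Theorem~\ref{T02} satisfies~\eqref{O2}. That solution is bounded and the inequalities are strict. By \eqref{serrin}, they persist, with the same $\nu$ and~$T$, for all Leray-Hopf solutions with forces in a neighborhood of $f_1+f^\nu$. Hence $f_1+f^\nu\in\mathcal O_j$. Since $\Vert f^\nu\Vert_{C^N}\le\nu^N$, and $N$ and $1/\nu$ can be taken as large as we wish, $f_1$ lies in the closure of~$\mathcal O_j$. This proves the claim.

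By Baire's theorem, $\bigcap_j\mathcal O_j$ is residual and dense in~$\cF$. Let $f$ belong to it, and let $\nu_j,T_j<1/j$ be as in \eqref{O1}--\eqref{O2}. The rigid rotation $u_0$ is a steady Euler flow, and $\nabla u_0$ is antisymmetric. The energy identity for $\uE-u_0$ therefore gives
\[
 \Vert\uE(t)-u_0\Vert_{L^2}\le\int_0^t\Vert f\Vert_{L^2}\,dt',\qquad 0\le t\le T_f.
\]
Given $T\in(0,T_f]$, we have $T_j<T$ for all large~$j$, and then
\[
 \sup_{[0,T]}\Vert u^{\nu_j}-\uE\Vert_{L^2}\ge\nu_j^{1/6+1/(2j)}-\nu_j,\qquad
 \nu_j\int_0^T\Vert\partial_yu^{\nu_j}\Vert_{L^2}^2\,dt\ge\nu_j^{1/3+1/j}.
\]
Letting $j\to\infty$ yields both assertions of Theorem~\ref{T01}.\qed

\end{document}
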